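\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Wider frequency gaps]{Wider frequency gaps in the thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension, a non-integer frequency $\lambda>2$ of the thin obstacle problem lies in some interval $(2k+1,2k+2)$, at distance more than $(2k+7)^{-1/2}$ from its endpoints. In particular, $3$ is the only frequency in $(2,\frac{10}3]$. In each fixed dimension $n\ge3$ we prove that the gap after $2k+1$ has exact order $1$, and that the gap before $2k+2$ has exact order $k^{-1/4}$. We also find a frequency strictly between $3$ and $\frac72$ in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}
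The purpose of this note is to enlarge, by explicit amounts that do not depend on the dimension, the frequency gaps $(2k,2k+1)$ found by Franceschini-Savin \cite{FS1} in the thin obstacle problem.

A continuous function $u$ on $\R^n$, even in $x_n$, solves the thin obstacle problem if it is harmonic outside its contact set $Z(u):=\{x_n=0,\ u=0\}$ and
\begin{equation}\label{top}
u\ge0,\qquad u_n\le0\qquad\text{on }\{x_n=0\}.
\end{equation}
Here the derivative $u_n$ is taken from the side $x_n>0$. Solutions are the local minimizers of the Dirichlet energy under the constraint $u\ge0$ on $\{x_n=0\}$, and they are locally $C^{1,1/2}$ in $\{x_n\ge0\}$, see \cite{AC}.

Blow-ups at free boundary points are homogeneous solutions, and their degrees are called frequencies. We write
$$\Lambda_n:=\{\lambda>0:\text{ some nonzero solution in $\R^n$ is $\lambda$-homogeneous}\},\qquad \Lambda:=\bigcup_n\Lambda_n .$$
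By adding a dummy variable we have $\Lambda_n\subset\Lambda_{n+1}$.

The set $\Lambda_2$ consists of the positive integers and the numbers $2k+\frac32$, $k\ge0$. Two restrictions are known to hold in all dimensions:
$$\Lambda\cap(0,2)=\{1,\tfrac32\},\qquad\qquad \Lambda\cap(2k,2k+1)=\emptyset .$$
The first is due to Athanasopoulos-Caffarelli-Salsa \cite{ACS}. The second is the theorem of \cite{FS1}, which Carducci-Colombo \cite{CC} extended to the fractional Laplacian.

Less is known in the remaining intervals $(2k+1,2k+2)$, $k\ge1$. By Colombo-Spolaor-Velichkov \cite{CSV} and Savin-Yu \cite{SY1} (see also Carducci-Velichkov \cite{CV}), each integer is isolated in $\Lambda_n$, with a gap that depends on both the integer and the dimension. In the opposite direction, Franceschini-Savin \cite{FS2} constructed an element of $\Lambda_3$ in each of these intervals, whose distance to $2k+2$ tends to zero as $k\to\infty$.

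Our main result is the following.

\begin{thm}\label{A}
Let $k\ge1$ be an integer and let $\delta_k:=(2k+7)^{-1/2}$. Then
$$\Lambda\cap(2k,2k+2)\ \subset\ \{2k+1\}\cup\big(2k+1+\delta_k,\ 2k+2-\delta_k\big).$$
In particular $\Lambda\cap(2,4)\subset\{3\}\cup(\frac{10}3,\frac{11}3)$.
\end{thm}

When the dimension is fixed and $k$ is large, the gaps are much wider.

\begin{thm}\label{B}
For each $n\ge3$ there is $c_n>0$ such that, for all integers $k\ge1$,
$$\Lambda_n\cap(2k,2k+2)\ \subset\ \{2k+1\}\cup\big[2k+1+c_n,\ 2k+2-c_nk^{-1/4}\big].$$
Moreover $\Lambda_3\cap(2k,2k+\frac43)=\{2k+1\}$.
\end{thm}

Both orders in Theorem \ref{B} are optimal, and neither gap reaches the two-dimensional frequency $2k+\frac32$.

\begin{thm}\label{C}
For every integer $k\ge1$ there are $\lambda_k',\lambda_k''\in\Lambda_3$ with
$$2k+1<\lambda_k'<2k+\tfrac32<\lambda_k''<2k+2,\qquad 2k+2-\lambda_k''\le 2k^{-1/4}.$$
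\end{thm}

Thus, for every $n\ge 3$, the gap that follows the frequency $3$ ends at a point of $[\frac{10}3,\frac72)$. To our knowledge no frequency in an interval $(2k+1,2k+\frac32)$ was known before. Frequencies in $(2k+\frac32,2k+2)$ were obtained in \cite{FS2} for large $k$, and observed there numerically for some small $k$. We do not know whether $c_n$ can be chosen independently of $n$.

The proofs use the Dirichlet-to-Neumann map for $\lambda$-homogeneous harmonic functions in a half-space, which is diagonal in the spherical harmonics of the equator. The argument of \cite{FS1} concerns the harmonic of degree zero, and we use all degrees at once. For $\lambda\in(2k+1,2k+2)$ the map is negative only on odd harmonics, while the odd part of a nonnegative function is dominated by its even part.

\section{Proof of Theorem \ref{A}}

Let $n\ge3$, let $S$ be the unit sphere of $\R^n$, and set $S^+:=S\cap\{x_n\ge0\}$ and $E:=S\cap\{x_n=0\}$. If $\phi$ is a distribution on $E$, then $\phi_\ell$ denotes its projection on the spherical harmonics of degree $\ell$, and $\|\cdot\|$ is the norm of $L^2(E)$. For $\lambda$-homogeneous functions, the Laplace equation becomes
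$$L_\lambda v:=\triangle_Sv+\mu_\lambda v=0,\qquad \mu_\lambda:=\lambda(\lambda+n-2).$$
We describe the Dirichlet-to-Neumann map of $L_\lambda$ by means of the function
$$\gamma(s):=\sqrt2\ \frac{\Gamma(\frac{s+1}2)}{\Gamma(\frac s2)}.$$

\begin{lem}\label{G}
We have $\gamma(s)\gamma(s+1)=s$ and $\gamma(-s)=-\tan(\frac{\pi s}2)\gamma(s+1)$. On $(0,\infty)$ the function $\gamma$ is positive, increasing and log-concave, and
$$\gamma(s)\le\sqrt s\le\gamma(s+1),\qquad \gamma(\tfrac43)<1,\qquad\gamma(\tfrac53)>1.1 .$$
\end{lem}

\begin{lem}\label{D}
Assume that $\lambda>0$ is not an integer, and let
$$m_\ell:=\gamma(\ell-\lambda)\,\gamma(\ell+\lambda+n-2)\ne0 .$$
Each $\phi\in H^{1/2}(E)$ is the trace of a unique solution $v\in H^1(S^+)$ of $L_\lambda v=0$. For every $w\in H^1(S^+)$, with trace $\psi$, we have
\begin{equation}\label{green}
\int_{S^+}\nabla v\cdot\nabla w-\mu_\lambda vw=\sum_{\ell\ge0}m_\ell\int_E\phi_\ell\,\psi_\ell .
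\end{equation}
In particular, if $v\in C^1(S^+)$ then $(-v_n)_\ell=m_\ell\phi_\ell$ on $E$.
\end{lem}

Let $u$ be a nonzero solution with non-integer frequency $\lambda$, and define
$$f:=u|_E\ge0,\qquad g:=-u_n|_E\ge0 .$$
By Lemma \ref{D} we have $g_\ell=m_\ell f_\ell$, and neither function vanishes identically. Hence $f_0,g_0>0$ and $m_0>0$. This rules out $\lambda\in(2k,2k+1)$, and it is the argument of \cite{FS1}.

To go further we use $fg=0$, which gives
\begin{equation}\label{id1}
\sum_\ell m_\ell\|f_\ell\|^2=\sum_\ell m_\ell^{-1}\|g_\ell\|^2=0 .
\end{equation}
The invariance of the problem under rotations of $\{x_n=0\}$ gives a second identity.

\begin{lem}\label{R}
We have $\sum_\ell\ell(\ell+n-3)\,m_\ell\|f_\ell\|^2=0$.
\end{lem}

The three lemmas are proved at the end of the section. From now on
$$\lambda=2k+1+\eps,\qquad k\ge1,\quad 0<\eps<1,\qquad t:=\cot\tfrac{\pi\eps}2>0 .$$
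By Lemma \ref{G}, for $\ell\le2k+2$ we have
\begin{equation}\label{sign}
\gamma(\ell-\lambda)=\begin{cases}\ t\,\gamma(\lambda+1-\ell)&\text{if $\ell$ is even},\\ -t^{-1}\gamma(\lambda+1-\ell)&\text{if $\ell$ is odd}.\end{cases}
\end{equation}
Thus $m_\ell<0$ exactly when $\ell\in J:=\{1,3,\dots,2k+1\}$.

We claim that, for every $A>0$ and for either choice of sign,
\begin{equation}\label{key}
\inf_{\ell\text{ even}}(A+\ell)\,\gamma(\ell-\lambda)^{\pm1}\ \le\ \max_{\ell\in J}\,(A+\ell)\,|\gamma(\ell-\lambda)|^{\pm1}.
\end{equation}
Indeed, let $w_\ell:=A+\ell(\ell+n-3)/n$. By \eqref{id1} and Lemma \ref{R},
$$\sum_\ell w_\ell m_\ell\|f_\ell\|^2=\sum_\ell w_\ell m_\ell^{-1}\|g_\ell\|^2=0 .$$
On the other hand, both for $\phi=f$ and for $\phi=g$,
$$\sum_{\ell\text{ even}}\|\phi_\ell\|^2-\sum_{\ell\text{ odd}}\|\phi_\ell\|^2=\int_E\phi(x)\phi(-x)\ge0 .$$
Since $\phi_0\neq0$, it follows that
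\begin{equation}\label{keyn}
\inf_{\ell\text{ even}}w_\ell\, m_\ell^{\pm1}\le\max_{\ell\in J}w_\ell\,|m_\ell|^{\pm1}.
\end{equation}
As $\Lambda_n\subset\Lambda_{n+1}$, we may let $n\to\infty$ in \eqref{keyn}. Write $m_\ell=\sqrt n\,r_\ell\,\gamma(\ell-\lambda)$. Since $\lambda>3$, Lemma \ref{G} gives $1\le r_\ell\le(n+\ell+\lambda)/n$. Hence $w_\ell r_\ell^{\pm1}\to A+\ell$ for each $\ell\in J$. Also $\ell(\ell-3)\ge(A+\ell)(\ell-A-3)$, so for $n$ large and all $\ell\ge0$
$$w_\ell r_\ell^{\pm1}\ge(A+\ell)\,\frac{n+\ell-A-3}{n+\ell+\lambda}\ge(A+\ell)\Big(1-\frac{A+\lambda+3}n\Big).$$
This proves \eqref{key}.

It remains to show that \eqref{key} fails when $\eps$ or $1-\eps$ is at most $\delta_k$. Set $X:=2k+7=\delta_k^{-2}\ge9$. The elementary inequality $\cot^2x\ge x^{-2}-\frac23$ on $(0,\frac\pi2)$ gives
\begin{equation}\label{cot}
\cot^2\tfrac{\pi s}2\ge0.405\,\big(s^{-2}-\tfrac53\big)\qquad\text{for }0<s<1 .
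\end{equation}

\smallskip
\emph{Case 1: $\eps\le\delta_k$.} We take the sign $+$ and $A=1$. The function $(1+\ell)\gamma(\ell-\lambda)$ increases for $\ell\ge2k+2$, and $(1+\ell)\gamma(\lambda+1-\ell)$ is log-concave on $[0,2k+2]$. By \eqref{sign}, the left side of \eqref{key} is therefore
$$t\min\{\gamma(\lambda+1),\,(2k+3)\gamma(\eps)\}\ge t\,(2k+3)\,\eps .$$
Here we used $\gamma(\lambda+1)\ge\sqrt{2k+1}\ge(2k+3)\delta_k$, and $\gamma(\eps)=\eps/\gamma(1+\eps)\ge\eps$, which holds because $\eps\le\frac13$. The right side is at most
$$t^{-1}\max_{0\le s\le\lambda+1}(1+s)\sqrt{\lambda+1-s}=\frac{2(\lambda+2)^{3/2}}{3\sqrt3\,t}\le\frac{0.385}t\,(X-\tfrac{11}3)^{3/2}.$$
By \eqref{cot} we have $t^2\eps\ge0.405\,(X-\frac53)/\sqrt X$. Since $\sqrt{X(X-11/3)}\le X-\frac{11}6$, inequality \eqref{key} implies
$$81\,(X-\tfrac53)(X-4)\le77\,(X-\tfrac{11}6)(X-\tfrac{11}3).$$
This reads $4X^2-\frac{71}2X+\frac{403}{18}\le0$, which is false for $X\ge9$.

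\smallskip
\emph{Case 2: $1-\eps\le\delta_k$.} We take the sign $-$ and $A:=(2.2/t)^2-(2k+1)$. Let $y:=\sqrt{2k+3}$. By \eqref{cot} with $s=1-\eps$ we have $t^{-2}\ge0.405\,(y^2+\frac73)$, hence
$$A\ge0.96\,y^2+6.5\ge4.4\,y .$$
For even $\ell<\lambda$ and for $\ell>\lambda$ we find, respectively,
$$\frac{A+\ell}{\gamma(\ell-\lambda)}\ge\frac A{ty}\ge\frac{4.4}t,\qquad\qquad\frac{A+\ell}{\gamma(\ell-\lambda)}\ge\frac{A+\ell}{\sqrt{\ell-\lambda}}\ge2\sqrt{A+\lambda}\ge\frac{4.4}t .$$
However $\eps\ge\frac23$, so for $\ell\in J$
$$\frac{A+\ell}{|\gamma(\ell-\lambda)|}\le\frac{t\,(A+2k+1)}{\gamma(5/3)}<\frac{4.4}t .$$
This contradicts \eqref{key}, and Theorem \ref{A} follows.

\begin{proof}[Proof of Lemma \ref{G}]
The two identities follow from the functional equation and the reflection formula for $\Gamma$. Since $\Gamma'/\Gamma$ is increasing and concave on $(0,\infty)$, the function $(\log\gamma)'$ is positive and decreasing there. Monotonicity gives $\gamma(s)^2\le s\le\gamma(s+1)^2$. Log-concavity gives, for $s>1$,
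$$\gamma(s)^4\ge\gamma(s-1)\gamma(s)^2\gamma(s+1)=s(s-1).$$
Using $\gamma(s)=\frac s{s+1}\gamma(s+2)$ we obtain
$$\gamma(\tfrac53)=\tfrac58\gamma(\tfrac{11}3)\ge\tfrac58(\tfrac{88}9)^{1/4}>1.1,\qquad\gamma(\tfrac13)=\tfrac7{40}\gamma(\tfrac{13}3)\ge\tfrac7{40}(\tfrac{130}9)^{1/4}>\tfrac13 .$$
The last inequality is equivalent to $\gamma(\frac43)<1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{D}]
The Dirichlet eigenvalues of $S^+$ are $\mu_1,\mu_2,\dots$. By the Fredholm alternative $v$ exists, is unique, and depends continuously on $\phi$. Since $m_\ell=O(\ell)$, by density it suffices to prove \eqref{green} when $\phi=Y$ is a homogeneous harmonic polynomial of degree $\ell$ in $x_1,\dots,x_{n-1}$.

This is a classical separation of variables. The function $Yh(x_n)$ is in the kernel of $L_\lambda$ provided that
$$(1-z^2)h''-(2\ell+n-1)zh'-4ab\,h=0,\qquad a:=\tfrac{\ell-\lambda}2,\quad b:=\tfrac{\ell+\lambda+n-2}2 .$$
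In the variable $1-z^2$ this is the hypergeometric equation with parameters $a$, $b$ and $c:=a+b+\frac12$. The solution that is regular at $z=1$ is $h(z)={}_2F_1(a,b;c;1-z^2)$. By the connection formula \cite[15.3.6]{AS} it is smooth on $[0,1]$, with
$$h(0)=\frac{\Gamma(c)\Gamma(\frac12)}{\Gamma(a+\frac12)\Gamma(b+\frac12)},\qquad h'(0)=\frac{\Gamma(c)\Gamma(-\frac12)}{\Gamma(a)\Gamma(b)} .$$
Thus $v=Yh/h(0)$ satisfies $-v_n=\gamma(2a)\gamma(2b)Y=m_\ell Y$ on $E$, and \eqref{green} is Green's formula.
\end{proof}

\begin{proof}[Proof of Lemma \ref{R}]
For $i<j<n$ let $R_{ij}:=x_i\p_j-x_j\p_i$ and $v:=R_{ij}u$. Then $v$ is continuous on $S$, even in $x_n$, and solves $L_\lambda v=0$ in $S\setminus Z(u)$. It vanishes on $S\cap Z(u)$, because the $C^1$ function $f$ attains its minimum there. Hence, for $\tau>0$, the function $v_\tau:=(|v|-\tau)^+\operatorname{sgn}v$ is Lipschitz with compact support in $S\setminus Z(u)$. Testing the equation with it we get
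$$\int_{\{|v|>\tau\}}|\nabla v|^2=\mu_\lambda\int_Sv\,v_\tau .$$
By monotone convergence as $\tau\to0$, we find that $v_\tau\to v$ in $H^1(S)$ and that $\int_{S^+}|\nabla v|^2-\mu_\lambda v^2=0$. Since $R_{ij}$ commutes with the projections, \eqref{green} gives $\sum_\ell m_\ell\|R_{ij}f_\ell\|^2=0$. We conclude by summing over $i<j<n$, as $\sum R_{ij}^2$ is the Laplacian of $E$.
\end{proof}

\section{Proof of Theorem \ref{B}}

We keep the notation above and set $N:=2k+2$. In this section $c,C$ denote positive constants that depend only on $n$.

We need to control the low odd modes of a nonnegative function by its \emph{low} even modes. The next lemma does this by the positive kernel method of Wiener, see \cite{Sh}, and see \cite{BDS} for related estimates on spheres. Part (b) is the classical majorant principle \cite[Chapter 7]{M}.

\begin{lem}\label{W}
Let $\phi\in L^2(E)$ be nonnegative. Then
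\begin{align*}
\text{\rm(a)}\quad&\sum_{\ell<N}\|\phi_\ell\|^2\le C\sum_{\ell\le N/2,\ \ell\text{ even}}\|\phi_\ell\|^2,\\
\text{\rm(b)}\quad&\sum_{\ell\in J}\|\phi_\ell\|^2\le3\sum_{\ell<N,\ \ell\text{ even}}\big(1-\tfrac\ell N\big)\|\phi_\ell\|^2\qquad\text{if }n=3.
\end{align*}
\end{lem}

For $\ell<N$ let $M_\ell:=\gamma(\lambda+1-\ell)\gamma(\lambda+\ell+n-2)$. In \eqref{id1} we discard the terms with $\ell\ge N$, which are nonnegative. By \eqref{sign} we are left with
\begin{align}
t^2\sum_{\ell<N,\ \ell\text{ even}}M_\ell\|f_\ell\|^2&\le\sum_{\ell\in J}M_\ell\|f_\ell\|^2,\label{ff}\\
\sum_{\ell<N,\ \ell\text{ even}}M_\ell^{-1}\|g_\ell\|^2&\le t^2\sum_{\ell\in J}M_\ell^{-1}\|g_\ell\|^2.\label{gg}
\end{align}
Lemma \ref{G} shows that
$$c\sqrt N\le M_\ell\le CN\quad\text{for }\ell<N,\qquad\qquad M_\ell\ge cN\quad\text{for }\ell\le N/2 .$$
By Lemma \ref{W}(a), inequality \eqref{ff} gives $t^2\le C$, and \eqref{gg} gives $N^{-1}\le Ct^2N^{-1/2}$. Therefore
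$$cN^{-1/4}\le\cot\tfrac{\pi\eps}2\le C,$$
which implies $c_n\le\eps\le1-c_nk^{-1/4}$.

If $n=3$ then $M_\ell=\gamma(\lambda+1-\ell)\gamma(\lambda+1+\ell)\le M_0$ by log-concavity. Since $\gamma$ increases and $\gamma(s)/s=1/\gamma(s+1)$ decreases, we also have
$$M_\ell\ge\big(1-\tfrac\ell{\lambda+1}\big)M_0\ge\big(1-\tfrac\ell N\big)M_0 .$$
Now \eqref{ff} and Lemma \ref{W}(b) give $t^2\le3$, that is $\eps\ge\frac13$. This proves Theorem \ref{B}.

\begin{proof}[Proof of Lemma \ref{W}]
(a) Let $d:=n-2$, and normalize the measure of $E$ to have mass one. Choose a maximal $\frac1{2N}$-separated set $\{z_i\}$ in $E$ for the geodesic distance. Split $E$ into Borel sets $E_i$ contained in the balls of radius $\frac1{2N}$ around the $z_i$, and let $a_i:=\int_{E_i}\phi$. We compare both sides of (a) with $N^d\sum a_i^2$.

Let $\rho:=1-\frac1{2N}$. The Poisson kernel
$$P(x,y)=\frac{1-\rho^2}{|x-\rho y|^{d+1}}\le\frac{CN^d}{(1+N|x-y|)^{d+1}}$$
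multiplies harmonics of degree $\ell$ by $\rho^\ell$, and $\rho^\ell\ge\frac12$ for $\ell<N$. By the separation of the points, $\sum_j(1+N|z_i-z_j|)^{-d-1}\le C$ for each $i$. Hence
$$\frac12\sum_{\ell<N}\|\phi_\ell\|^2\le\iint P\,\phi(x)\phi(y)\le\sum_{i,j}\frac{CN^d\,a_ia_j}{(1+N|z_i-z_j|)^{d+1}}\le CN^d\sum_ia_i^2 .$$

Next let $q:=\lfloor N/4\rfloor\ge1$. The homogeneous polynomials of degree $q$ form a subspace of $L^2(E)$ of dimension $D=\binom{q+d}d\ge cN^d$, invariant under the orthogonal group. Its reproducing kernel is $G(x\cdot y)$, where $G$ is a polynomial of degree at most $q$ with the parity of $q$, and
$$|G(x\cdot y)|\le G(1)=D=\int_EG(x\cdot y)^2\,dy .$$
The kernel $K:=G^2/D$ is nonnegative, has integral one, and is an even polynomial of degree at most $N/2$. By the Funk-Hecke formula it multiplies harmonics of degree $\ell$ by a number that is at most $1$, and that vanishes if $\ell$ is odd or $\ell>N/2$. Bernstein's inequality for trigonometric polynomials gives $G(\cos\theta)\ge D(1-q|\theta|)$, so $K\ge D/4$ on each $E_i\times E_i$. Since $\phi\ge0$,
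$$\sum_{\ell\le N/2,\ \ell\text{ even}}\|\phi_\ell\|^2\ge\iint K(x\cdot y)\,\phi(x)\phi(y)\ge cN^d\sum_ia_i^2 .$$

(b) Now $E$ is a circle. Let $F\ge0$ be the Fej\'er kernel, with Fourier coefficients $(1-|\ell|/N)^+$. The kernel $\tilde F:=(1+2\cos N\theta)F$ has nonnegative coefficients, equal to $1$ for $|\ell|\le N$, and $|\tilde F|\le3F$. The even and odd parts of $\phi$ under $x\mapsto-x$ satisfy $|\phi^o|\le\phi^e$. Thus
$$\sum_{\ell\in J}\|\phi_\ell\|^2\le\int_E\phi^o\,(\tilde F*\phi^o)\le3\int_E\phi^e\,(F*\phi^e),$$
which is (b).
\end{proof}

\section{Proof of Theorem \ref{C}}

Fix $n=3$ and $k\ge1$. For $\lambda\in I:=(2k+1,2k+2)$ consider the two quadratic forms that appear in \eqref{id1},
$$Q_\lambda^\pm(\phi):=\sum_\ell m_\ell^{\pm1}\|\phi_\ell\|^2,\qquad\phi\in H^{\pm1/2}(E).$$
If one of them is positive on all nonzero $\phi\ge0$, then $\lambda$ is not a frequency. Conversely, a negative value produces a frequency.

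\begin{lem}\label{V}
Let $\lambda_0\in I$. If $Q^+_{\lambda_0}(\phi)<0$ for some $\phi\ge0$, then $\Lambda_3$ meets $(2k+1,\lambda_0)$. If $Q^-_{\lambda_0}(\phi)<0$ for some $\phi\ge0$, then $\Lambda_3$ meets $(\lambda_0,2k+2)$.
\end{lem}

We first check both hypotheses at $\lambda=2k+\frac32$. Write $x_2+ix_3=re^{i\theta}$ with $\theta\in[0,\pi]$, and let $U_\alpha:=r^\alpha\cos\alpha\theta$. For $a,b\in\R$ define
$$v:=\Big(a+\frac1{2(\lambda-1)}\Big)U_\lambda+2b\,x_1U_{\lambda-1}+\Big(x_1^2-\frac{r^2}{2(\lambda-1)}\Big)U_{\lambda-2}.$$
For $k=1$, functions of this form describe the half-space solutions of Savin-Yu \cite{SY2}. We will choose parameters for which exactly one of the two inequalities in \eqref{top} fails.

Since $\triangle(r^2U_\alpha)=4(\alpha+1)U_\alpha$, the $\lambda$-homogeneous function $v$ is harmonic in $\{x_3>0\}$. It is $C^1$ up to the boundary because $\lambda-2\ge\frac32$. Let $f:=v|_E$ and $g:=-v_3|_E$. Where $x_2\ge0$ we have $g=0$ and
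$$f=r^{\lambda-2}\big[x_1^2+2b\,x_1r+a\,r^2\big].$$
Where $x_2\le0$ we have $f=0$ and
$$g=r^{\lambda-3}\Big[(\lambda-2)x_1^2-2b(\lambda-1)x_1r+\Big(\lambda a+\frac1{\lambda-1}\Big)r^2\Big].$$
As $fg=0$ and $g_\ell=m_\ell f_\ell$, for smooth $\psi$ and $\tau>0$ we get
\begin{equation}\label{var}
\begin{aligned}
Q_\lambda^+(f+\tau\psi)&=2\tau\int_Eg\psi+\tau^2Q_\lambda^+(\psi),\\
Q_\lambda^-(g+\tau\psi)&=2\tau\int_Ef\psi+\tau^2Q_\lambda^-(\psi).
\end{aligned}
\end{equation}

If $a=b=1$ then $f\ge0$. On the other hand $g$ is negative somewhere, since the reduced discriminant of its bracket is
$$(\lambda-1)^2-(\lambda-2)\Big(\lambda+\frac1{\lambda-1}\Big)=\frac1{\lambda-1}>0 .$$
If $b=0$ and $a=-\frac1{\lambda(\lambda-1)}$ then $g\ge0$, while $f(e_2)=a<0$. For suitable $\psi\ge0$ and small $\tau$, these two choices make the first and the second line of \eqref{var} negative, respectively. Lemma \ref{V} now gives frequencies $\lambda_k'\in(2k+1,2k+\frac32)$ and $\lambda_k''\in(2k+\frac32,2k+2)$.

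This proves the theorem when $2k^{-1/4}\ge\frac12$. Otherwise we choose $\lambda''_k$ differently. Take $\lambda=2k+2-2k^{-1/4}$, so that $t=\tan(\pi k^{-1/4})\ge\pi k^{-1/4}$. Let $\phi:=1+\cos((2k+1)\omega)\ge0$, where $\omega$ is the angle on $E$. By Lemma \ref{G} we have $M_0\ge2k$ and $M_{2k+1}\le\sqrt{2(4k+4)}\le4\sqrt k$. Therefore
$$\frac1\pi\,Q_\lambda^-(\phi)=\frac2{tM_0}-\frac t{M_{2k+1}}\le\frac1{tk}\Big(1-\frac{t^2\sqrt k}4\Big)<0 ,$$
and Lemma \ref{V} gives a frequency $\lambda_k''\in(2k+2-2k^{-1/4},2k+2)$. Theorem \ref{C} follows.

\begin{proof}[Proof of Lemma \ref{V}]
We treat the two signs together. On $H:=H^{\pm1/2}(E)$ we use the norm $\|\phi\|_H^2=\sum(1+\ell)^{\pm1}\|\phi_\ell\|^2$, and we set
$$\mathcal K:=\Big\{\phi\in H:\ \phi\ge0,\ \int_E\phi=1\Big\},\qquad\sigma(\lambda):=\inf_{\mathcal K}Q_\lambda^\pm .$$
The set $\mathcal K$ is closed and convex. Its elements are probability measures on the circle, so $\|\phi_0\|^2=\frac1{2\pi}$ and $\|\phi_\ell\|^2\le\frac1\pi$.

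Each $m_\ell$ is a continuous nonvanishing function of $\lambda\in I$, and by Lemma \ref{G} we have $m_\ell/(1+\ell)\to1$ as $\ell\to\infty$, uniformly in $I$. Hence $Q_\lambda^\pm$ is a bounded form on $H$, continuous in $\lambda$ in the operator norm. Only the finitely many terms with $\ell\in J$ are negative, so $Q^\pm_\lambda$ is weakly lower semicontinuous and
$$Q_\lambda^\pm(\phi)\ge c\|\phi\|_H^2-C\qquad\text{on }\mathcal K,$$
with $c,C>0$ locally uniform in $\lambda\in I$. It follows that the infimum is attained and that $\sigma$ is continuous in $I$.

Keeping only the terms with $\ell\in\{0\}\cup J$ and using \eqref{sign}, we find
$$\sigma(\lambda)\ge c\,t^{\pm1}-C\,t^{\mp1},$$
where now $c,C>0$ depend only on $k$. So $\sigma>0$ near $2k+1$ for the sign $+$, and near $2k+2$ for the sign $-$. Since $\sigma(\lambda_0)<0$, there is $\lambda$ in the required interval with $\sigma(\lambda)=0$. We show that it is a frequency.

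Let $\phi\in\mathcal K$ be a minimizer, and let $\phi^*:=\sum m_\ell^{\pm1}\phi_\ell\in H^{\mp1/2}(E)$. By homogeneity,
$$Q_\lambda^\pm(\phi+\tau\psi)\ge0=Q_\lambda^\pm(\phi)\qquad\text{for all smooth $\psi\ge0$ and $\tau\ge0$.}$$
Differentiating at $\tau=0$ we obtain $\phi^*\ge0$. Put $(f,g):=(\phi,\phi^*)$ for the sign $+$, and $(f,g):=(\phi^*,\phi)$ for the sign $-$. In both cases $f\ne0$ and
$$0\le f\in H^{1/2}(E),\qquad0\le g\in H^{-1/2}(E),\qquad g_\ell=m_\ell f_\ell,\qquad\langle g,f\rangle=0 .$$

Extend $f$ to $S^+$ by Lemma \ref{D}, and then to a $\lambda$-homogeneous function $u\in H^1_{\rm loc}(\R^3)$ that is even in $x_3$. Let $B_1^+:=B_1\cap\{x_3>0\}$, and let $w\in H^1(B_1^+)$ agree with $u$ on $S^+$ and be nonnegative on $\{x_3=0\}$. We integrate by parts in the radial variable $\rho$ and apply \eqref{green} on each half-sphere. This gives
$$\int_{B_1^+}\nabla u\cdot\nabla(w-u)=\int_0^1\rho^{\lambda}\,\big\langle g,\,w(\rho\,\cdot)-\rho^\lambda f\big\rangle\,d\rho=\int_0^1\rho^\lambda\,\langle g,w(\rho\,\cdot)\rangle\,d\rho\ge0 .$$
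Thus $u$ minimizes the Dirichlet energy in $B_1$ under the constraint $u\ge0$ on $\{x_3=0\}$. It is a nonzero $\lambda$-homogeneous solution, so $\lambda\in\Lambda_3$.
\end{proof}

\end{document}
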